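\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I^\sharp}

\begin{document}
\title[Time-dependent hyperbolic systems with several wave speeds]{Finding all time-dependent coefficients of a hyperbolic system with several wave speeds from the Dirichlet to Neumann map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study second order hyperbolic systems in which every coefficient, including the matrix valued principal part, is an unknown smooth function of space and time. We assume that the fastest speed is simple and that the characteristic variety is normal, which is a generic algebraic condition. If the system is homogeneous outside the domain and at late times, then the Dirichlet to Neumann map determines all the coefficients, with H\"older stability and with no gauge freedom, in the whole region reached by the waves. No smallness, analyticity, non-trapping or absence of caustics is assumed. With final data, nothing needs to be known at late times. The results apply to the density and the full stiffness tensor of a time-dependent anisotropic elastic body. A second argument covers arbitrary time-dependent Lam\'e systems.
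\end{abstract}
\maketitle

\section{Introduction and main results}

Throughout, $\Omega$ is a smooth bounded convex open subset of $\R^n$, $n\ge2$. Given $T>0$, we put $Q=\Omega\times(0,T)$, $\Sigma=\p\Omega\times(0,T)$ and $z=(x,t)$. Waves in a solid travel at several speeds, which depend on their direction and polarization. When the medium also evolves in time, they are governed by an operator
\begin{equation}\label{L}
\cL=\p_t^2-\sum_{j,l=1}^nG^{jl}(x,t)\p_j\p_l+\sum_{j=1}^nV^j(x,t)\p_j+p(x,t)
\end{equation}
whose coefficients are smooth real $N\times N$ matrices, $N\ge2$. We assume that
\begin{equation}\label{pos}
(G^{jl})^{\mathsf T}=G^{lj},\qquad \sum_{j,l}Y_j\cdot G^{jl}Y_l>0\quad\text{for }0\ne(Y_1,\dots,Y_n)\in(\R^N)^n.
\end{equation}
No symmetry is imposed on $V$ or $p$. The wave speeds are the square roots of the eigenvalues of $G(z,\xi)=\sum G^{jl}(z)\xi_j\xi_l$, $|\xi|=1$. Our aim is to recover $G$, $V$ and $p$ simultaneously by observing the solutions of
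\begin{equation}\label{ibvp}
\left\{\begin{array}{ll}
\cL u=0&\text{in }Q,\\
u(\cdot,0)=u^0,\quad\p_tu(\cdot,0)=u^1&\text{in }\Omega,\\
u=f&\text{on }\Sigma.
\end{array}\right.
\end{equation}

Most work on time-dependent coefficients takes the principal part to be known and scalar. Stefanov \cite{St} recovered a potential, and Kian \cite{Ki} a damping term and a potential. Our starting point is the paper of Bellassoued and Ben A\"{\i}cha \cite{BB} on $\p_t^2-\Delta+V\cdot\nabla+p$. For three sets of data, they obtain logarithmic stability for a velocity field of known divergence and double logarithmic stability for the potential. Lower order terms on a known Lorentzian manifold are treated in \cite{AFO,FO}, and on vector bundles in \cite{GO}.

An unknown principal part is harder to treat. For one equation, Eskin \cite{Es} assumed analyticity in time. Oksanen, Rakesh and Salo \cite{ORS} recently proved uniqueness up to a diffeomorphism for two smooth metrics, one of which is close to the Minkowski metric or, more generally, carries suitable global families of caustic-free plane waves. See also \cite{CJLT}.

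For systems with several speeds, the results we know concern time-independent media. We refer to \cite{SUV,DDDZ} for isotropic elasticity, to \cite{dHNZ,CNO} for piecewise analytic and piecewise constant anisotropic media, and to \cite{ISSW} for boundary determination. To our knowledge, uniqueness of a time-dependent principal part with more than one speed has been open, even for small perturbations of a homogeneous Lam\'e system. We prove it here for perturbations of any size.

We need some notation. Write $\nabla$ for the gradient in $x$ and $d$ for the gradient in $z$. For $\zeta=(\xi,\tau)$, let
$$\sigma(z,\zeta)=\tau^2I-G(z,\xi),\qquad v(z,\xi)=\big(\text{largest eigenvalue of }G(z,\xi)\big)^{1/2}.$$
Fix an operator $\cL_0=\p_t^2-G_0(\nabla)$ of the form \eqref{L} with constant coefficients, and let $v_{\min}$ be its smallest wave speed.
\begin{itemize}
\item We call $\cL$ \emph{admissible} if it is smooth on $\R^n\times[0,T]$, equals $\cL_0$ for $x\notin\Omega$, and the largest eigenvalue of $G(z,\xi)$ is simple for all $z$ and all real $\xi\neq0$.
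\item We call $\cL$ \emph{non-degenerate} if, for each $z$, the set
\begin{equation}\label{nd}
\{\zeta\in\C^{n+1}:\ \det\sigma(z,\zeta)=0,\ \p_\zeta\det\sigma(z,\zeta)=0\}
\end{equation}
has codimension at least three in $\C^{n+1}$.
\end{itemize}
The slower speeds may cross, so conical refraction is allowed. Non-degeneracy is a pointwise condition that holds outside a proper algebraic set of symbols $G$. It cannot simply be dropped (see Section \ref{S5}).

A Lipschitz curve $(x(t),t)$ is \emph{causal} if $|\dot x\cdot\xi|\le v(x,t,\xi)$ for all $\xi$. Let $D(z)$ be the set of $y\in\R^n$ such that a causal curve joins $(y,0)$ to $z$. An index $i=1,2$ refers to the operator $\cL_i$. The region reached by waves sent from $\Sigma$ is
$$\cI=\{z\in\overline Q:\ D_1(z)\not\subset\overline\Omega\}.$$
For a compact set $K$, we put
$$\|\cL_1-\cL_2\|_K=\sup_{z\in K,\,|\xi|=1}\big(|G_1-G_2|+|V_1-V_2|+|p_1-p_2|\big).$$
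In the first three theorems, $\cL_1$ is admissible and non-degenerate, and $\mathcal S$ is a set of admissible operators that is compact in the $C^\infty$ topology. Taking $\mathcal S=\{\cL_2\}$ gives uniqueness among all admissible operators.

Our first data set is the Dirichlet to Neumann map $\Lambda:f\mapsto\p_\nu u|_\Sigma$, where $u^0=u^1=0$ and $\nu$ is the outward normal. In all operator norms, the inputs are smooth and compatible, and are measured in $C^{m_0}$ for an arbitrary fixed $m_0\ge3$. Neumann data are measured in $L^2(\Sigma)$, and final data in $H^1(\Omega)\times L^2(\Omega)$.

\begin{theorem}\label{T1}
Let $0<T_0<T-\operatorname{diam}(\Omega)/v_{\min}$, and assume that $\cL_1$ and the elements of $\mathcal S$ equal $\cL_0$ for $t\ge T_0$. For every compact $K\subset\cI$ there are $C,\theta>0$ such that
$$\|\cL_1-\cL_2\|_K\le C\|\Lambda_1-\Lambda_2\|^\theta\qquad\text{for all }\cL_2\in\mathcal S.$$
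\end{theorem}

The operators need not agree in $Q\setminus\cI$. The region $\cI$ is optimal, because solutions with zero initial data vanish outside it. The assumption at late times can be removed if we use the response operator $\mathcal R:f\mapsto(\p_\nu u|_\Sigma,u(\cdot,T),\p_tu(\cdot,T))$, still with zero initial data.

\begin{theorem}\label{T2}
For every $T>0$ and every compact $K\subset\cI$ there are $C,\theta>0$ such that
$$\|\cL_1-\cL_2\|_K\le C\|\mathcal R_1-\mathcal R_2\|^\theta\qquad\text{for all }\cL_2\in\mathcal S.$$
\end{theorem}

The whole cylinder is reached by varying the initial data, that is, by using the operator $\Gamma:(f,u^0,u^1)\mapsto(\p_\nu u|_\Sigma,u(\cdot,T),\p_tu(\cdot,T))$.

\begin{theorem}\label{T3}
Assume that the elements of $\mathcal S$ equal $\cL_1$ in a fixed neighborhood of $\{t=0\}$. There are $C,\theta>0$ such that
$$\|\cL_1-\cL_2\|_{\overline Q}\le C\|\Gamma_1-\Gamma_2\|^\theta\qquad\text{for all }\cL_2\in\mathcal S.$$
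\end{theorem}

Finally, consider the operator of linear elasticity,
$$\mathcal Eu=\p_t\big(\rho(x,t)\p_tu\big)-\operatorname{div}\big(\mathbf C(x,t)\nabla u\big),\qquad N=n.$$
Here $\rho>0$ equals $1$ outside $\Omega$, and $\mathbf C$ has the usual symmetries and is positive definite on symmetric matrices. The operator $\cL=\rho^{-1/2}\mathcal E\rho^{-1/2}$ has the form \eqref{L}. To arrange \eqref{pos}, add to $\mathbf CY:Y$ a small multiple of $(\operatorname{tr}Y)^2-\operatorname{tr}(Y^2)$, which does not change $G(z,\xi)$. For an isotropic medium, the largest speed is automatically simple.

\begin{theorem}\label{T4}
Fix an elastic medium $(\rho_1,\mathbf C_1)$, and let $(\rho_2,\mathbf C_2)$ range over a $C^\infty$-compact set of media. Assume that all the associated operators are admissible, and that $\rho_1=\rho_2$ near $t=T$ (and also near $t=0$ in the case of Theorem \ref{T3}). Suppose that
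\begin{itemize}
\item[(a)] $\cL_1$ is non-degenerate, or
\item[(b)] all the media are isotropic.
\end{itemize}
Then, under their remaining assumptions, Theorems \ref{T1}--\ref{T3} hold with the supremum of $|\rho_1-\rho_2|+|\mathbf C_1-\mathbf C_2|$ on the left-hand side.
\end{theorem}

The condition on $\rho$ makes the data of $\mathcal E$ and $\cL$ equivalent. Part (b) shows in particular that, for $T$ large, the Dirichlet to Neumann map determines \emph{any} smooth compactly supported space-time perturbation $(\rho,\lambda,\mu)$ of a homogeneous Lam\'e system, wherever the waves reach it. For $n=3$, part (a) recovers 22 functions of four variables. Our method does not treat systems whose fastest speed changes multiplicity, such as crystal optics, and it gives no explicit exponent $\theta$.

The proofs build on several earlier ideas. Krishnan, Rakesh and Senapati \cite{KRS}, adapting the method of Bukhgeim and Klibanov \cite{BK}, estimated delayed progressing waves behind their fronts from final data. The use of eikonal functions as coordinates, and the comparison of waves with different fronts, come from \cite{ORS}. De Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{dHILV} showed that a piece of one sheet of a generic slowness surface determines the other sheets.

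We add two main ingredients. The first is a localization along first arrival rays, which makes global assumptions on the rays unnecessary. The second is the observation that the map between the solutions of the two systems is, to leading order, a first order differential operator. The fastest polarizations are eigenvectors of its symbol, and non-degeneracy forces this symbol to be scalar. The slower waves are never constructed.

Section \ref{S2} reduces the theorems to a statement in the whole space, which is proved in Section \ref{S3}. Section \ref{S4} treats elasticity, and Section \ref{S5} discusses non-degeneracy.

\section{Reduction to a problem in the whole space}\label{S2}

We prove uniqueness and stability together. Suppose that one of the estimates fails. Then there is a sequence of operators $\cL_{2,k}$ for which the left-hand side $d_k$ and the distance $\varepsilon_k$ between the data satisfy $d_k>k\varepsilon_k^{1/k}$. Along a subsequence, $\cL_{2,k}$ converges in $C^\infty$ to an admissible operator $\cL_{2,\infty}$. Put $\delta_k=d_k/k$, so that $\delta_k\to0$.

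A sequence of numbers is \emph{negligible} if it is $O(\delta_k^q)$ for every $q$. Thus $\varepsilon_k$ is negligible, and it is enough to show that $d_k$ is negligible, since this contradicts $d_k=k\delta_k$. From now on we omit the index $k$ and write $\cL_2$ for the sequence.

A sequence of smooth functions is \emph{moderate} if each of its $C^m$ norms on compact sets is bounded by some power of $1/\delta_k$. We write $f\approx0$ if all these norms are negligible. By the Gagliardo--Nirenberg inequalities, a moderate sequence whose local $L^1$ norms are negligible satisfies $f\approx0$, also up to a smooth boundary. We use this repeatedly. A reader interested only in uniqueness may take constant sequences and read $\approx$ as equality.

The \emph{rays} of an admissible operator are the curves given by $\dot x=-\p_\xi v$, $\dot\xi=\p_xv$, $\xi\ne0$. For a smooth function $g$ on $\R^n$, set
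$$\Psi[g](z)=\max_{y\in D(z)}g(y).$$
This function is nondecreasing along causal curves. We use three standard facts.
\begin{itemize}
\item[(F1)] A solution of $\cL u=f$ in $\R^n\times[0,T]$ is supported in the causal future of the supports of $f$ and of its initial data. The same holds backward in time. This is the sharp finite speed theorem \cite{JMR}, applied to the symmetric hyperbolic system for $(u,\p_tu,\nabla u)$.
\item[(F2)] The set $D(z)$ is compact and depends continuously on $z$ and $\cL$. If $y$ maximizes $g$ on $D(z)$ and $\nabla g(y)\ne0$, then $z$ lies on the ray with initial data $(y,\nabla g(y))$. The last statement is the Pontryagin principle for the Mayer problem with dynamics $\dot x=-b\,\p_\xi v(x,t,\omega)$, $0\le b\le1$, $|\omega|=1$; see \cite[Chapter 7]{CS}.
\item[(F3)] If a ray joins $(y,0)$ to $z$, then every neighborhood of $y$ supports smooth initial data whose solution is not identically zero in a prescribed neighborhood of $z$. This follows from the propagation of singularities along simple characteristics \cite{De} and mollification.
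\end{itemize}

Let $g$ be a nonconstant affine function. Denote by $u_1,u_2$ the solutions of $\cL_iu_i=0$ in $\R^n\times[0,T]$ with the same initial data. Consider the following conditions.
\begin{itemize}
\item[(H1)] $\cL_1=\cL_2$ in a fixed neighborhood of $\{g>0\}\times\{0\}$.
\item[(H2)] For all moderate initial data supported in a fixed compact subset of $\{g>0\}$, the Cauchy data of $u_1-u_2$ at $t=T$ are $\approx0$.
\end{itemize}

\begin{lemma}\label{red}
In the settings of Theorems \ref{T1} and \ref{T2}, conditions (H1) and (H2) hold if $g\le0$ on $\Omega$. In the setting of Theorem \ref{T3}, they hold for every $g$.
\end{lemma}

\begin{proof}
Condition (H1) is clear. Let $\tilde u$ solve \eqref{ibvp} for $\cL_2$, with the initial and Dirichlet data of $u_1$. Extend $\tilde u$ by $u_1$ outside $\Omega$. The extension is continuous, and
$$\cL_2\tilde u=G_0(\nu)\,\p_\nu(\tilde u|_Q-u_1)\,\delta_\Sigma.$$
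The right-hand side is negligible in $L^2(0,T;H^{-1}(\R^n))$. Hence the Cauchy data of $u_2-\tilde u$ are negligible in $L^2\times H^{-1}$, uniformly in time. If the final data are measured, those of $\tilde u-u_1$ are negligible too, and (H2) follows.

In the setting of Theorem \ref{T1}, we obtain that $w=u_1-u_2$ is $\approx0$ outside $\Omega$. It has bounded support and solves $\cL_0w=0$ for $t\ge T_0$. Let $|\omega|=1$, and let $e$ be a unit eigenvector of $G_0(\omega)$ with eigenvalue $b^2$. Then
$$R(s,t)=\int_{x\cdot\omega=s}e\cdot w(x,t)\,dS(x)$$
satisfies $\p_t^2R=b^2\p_s^2R$ for $t\ge T_0$. It is $\approx0$ for $s$ outside an interval of length at most $\operatorname{diam}\Omega$. The functions $(\p_t\pm b\p_s)R$ are constant along characteristics, and no characteristic stays in that interval throughout $[T_0,T]$. So $R$ and $\p_tR$ are negligible, uniformly in $\omega$ and $e$. Since $w$ is moderate, the Fourier slice formula gives (H2).
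\end{proof}

The main step is the following theorem.

\begin{theorem}\label{whole}
Assume (H1) and (H2), and let $\cL_1$ be non-degenerate. Then the coefficients of $\cL_1-\cL_2$ are $\approx0$ in $\{\Psi_1[g]>0\}$.
\end{theorem}

\section{Determination of the coefficients from the final state}\label{S3}

It is convenient to extend the operators slightly beyond $t=T$, preserving their admissibility and convergence. Non-degeneracy is not used before Subsection \ref{gauge}.

\subsection{Construction of progressing waves}
Let $\cL$ be admissible and let $z_0=(x_0,t_0)\in\overline\Omega\times(0,T]$. Let $y_0$ maximize the affine function $g$ on $D(z_0)$, and let $\gamma$ be the ray from $(y_0,0)$ to $z_0$ given by (F2). For small $\eta\in\R^n$, put
$$g_\eta(y)=g(y)-\kappa|y-y_0|^2+\eta\cdot(y-y_0),\qquad\psi^\eta=\Psi[g_\eta].$$
Here $\kappa>0$ is fixed so small that $g_\eta$ has no critical point in a ball containing all the sets $D(z)$ that occur below.

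\begin{lemma}\label{phase}
For small $\eta$, the function $\psi^\eta$ is smooth in a fixed neighborhood of $\gamma$, where it satisfies $\p_t\psi^\eta=v(z,\nabla\psi^\eta)>0$. This remains true for admissible operators near $\cL$, with continuous dependence in $C^\infty$. The map $\eta\mapsto\nabla\psi^\eta(z_0)$ is a local diffeomorphism at $0$.
\end{lemma}

\begin{proof}
For $z\in\gamma$ we have $y_0\in D(z)\subset D(z_0)$, and hence
\begin{equation}\label{strict}
g_0(y)\le g_0(y_0)-\kappa|y-y_0|^2,\qquad y\in D(z).
\end{equation}
Let $x(t;y,\eta)$ be the ray with initial data $(y,\nabla g_\eta(y))$. We claim that $\p_yx(t;y_0,0)$ is invertible for $0\le t\le t_0$.

Suppose that it annihilates a vector $e\ne0$ at some time $t'$. The corresponding variation of $\gamma$ is then tangent to a family of rays that all pass through $\gamma(t')$. Their initial data $(y(b),\xi(b))$ satisfy $y'(0)=e$ and $\xi'(0)=g_0''e$. Since $v$ is homogeneous of degree one, the flow preserves $\xi\cdot dx$, so $\xi(b)\cdot y'(b)=0$. This identity and its derivative at $b=0$ give $g_0(y(b))=g_0(y_0)+O(b^3)$. As $y(b)\in D(\gamma(t'))$, this contradicts \eqref{strict}.

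Now take $z$ near $\gamma$, $\eta$ small, and an operator near $\cL$. By \eqref{strict} and (F2), every maximizer $y$ of $g_\eta$ on $D(z)$ is close to $y_0$ and solves $x(t;y,\eta)=x$. By the claim, it is a smooth function $y(z,\eta)$. Thus $\psi^\eta=g_\eta(y(z,\eta))$ is the solution of the eikonal equation given by the method of characteristics. Finally, differentiating the maximum gives $\p_\eta\psi^\eta=y(z,\eta)-y_0$, whose $x$-derivative is invertible.
\end{proof}

Let $H$ be the Heaviside function and $s_0=g(y_0)$. We write $\sigma(\zeta,\zeta')$ and $G(\xi,\xi')$ for the symmetric bilinear maps associated with $\sigma$ and $G$.

\begin{lemma}\label{wave}
Let $\eta$ be small and $\psi=\psi^\eta$. There is a smooth function $U(z,s)$ near $(z_0,s_0)$ such that
\begin{gather}
U=(\psi-s)a+\tfrac12(\psi-s)^2a'+O(|\psi-s|^3),\qquad a(z)\neq0,\quad\sigma(z,d\psi)a=0,\label{exp}\\
\cL U=0\quad\text{for }s\le\psi(z).\label{behind}
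\end{gather}
Near $z_0$, the function $H(\psi-s)U$ is the restriction of a solution of $\cL u=0$ in the whole space. Its initial data are supported as close to $y_0$ as we wish, and are bounded in $H^{5/4}\times H^{1/4}$.
\end{lemma}

\begin{proof}
Following Lax \cite{La}, we insert $\sum_{m\ge1}(\psi-s)_+^ma^{(m)}/m!$ into the equation. With $a^{(m)}=0$ for $m\le0$, we obtain
\begin{equation}\label{tr}
\sigma(d\psi)a^{(m+2)}+\big(2\sigma(d\psi,\p)+(\cL-p)(\psi I)\big)a^{(m+1)}+\cL a^{(m)}=0,\qquad m\ge-1.
\end{equation}
The symmetric matrix $\sigma(d\psi)$ has a one-dimensional kernel. The component of each amplitude orthogonal to this kernel is a differential expression in the preceding amplitudes. The remaining component solves a linear ordinary differential equation along the rays, which is homogeneous for $a^{(1)}$. We can therefore solve \eqref{tr} up to a time slightly beyond $t_0$, with all amplitudes supported in a thin tube of rays around $\gamma$ and with $a^{(1)}(z_0)\neq0$.

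Let $A(z,s)$ be a Borel sum of $\sum(\psi-s)^ma^{(m)}/m!$, supported in the tube. Then $\cL(H(\psi-s)A)=H(\psi-s)\cL A$ is smooth in $(z,s)$. Solve $\cL R=-H(\psi-s)\cL A$ with zero initial data. The solution is smooth in $(z,s)$. Since $\Psi[g_\eta]$ is nondecreasing along all causal curves, (F1) shows that $R=0$ where $\Psi[g_\eta]<s$. Thus $U=A+R$ has the required properties.
\end{proof}

\subsection{Comparison of the waves}\label{comp}
Let $S$ be the set of points of $\R^n\times[0,T]$ that have no neighborhood in which $\cL_1\approx\cL_2$. It is a compact subset of $\overline Q$. Suppose, contrary to Theorem \ref{whole}, that $\max_S\Psi_1[g]>0$. Choose $\epsilon>0$ with $\epsilon T<\max_S\Psi_1[g]$. Let $z_0\in S$ maximize $\Psi_1[g]+\epsilon t$ on $S$, with maximum value $m_*$. Put
$$\cO=\{z\in\R^n\times[0,T]:\ \Psi_1[g](z)+\epsilon t>m_*\}.$$
This relatively open set contains the $\cL_1$-causal future of each of its points, and $\cL_1\approx\cL_2$ in it. Moreover, $\Psi_1[g]>0$ in $\cO$ and at $z_0$, so $t_0>0$ by (H1). \emph{We shall reach a contradiction by proving that $\cL_1\approx\cL_2$ near $z_0$.}

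Let $y_0$ maximize $g$ on $D_1(z_0)$, and define $g_\eta$ as above. Near $z_0$, put $\phi=\psi_1^0+\epsilon t-m_*$. Since $\psi_1^0\le\Psi_1[g]$, with equality at $z_0$, we have
\begin{equation}\label{phi}
\phi(z_0)=0,\qquad\{\phi>0,\ t\le T\}\subset\cO,\qquad\p_t\phi>v_1(z,\nabla\phi)>0.
\end{equation}
In particular, $z_0\in\overline\cO$.

We write $f\sim0$ if, near $z_0$, both $f$ and $df$ are uniformly negligible on compact subsets of $\cO$ and of $\{t=T\}$. For a function of $(z,s)$, this is required only for $s\le\psi_1(z)$.

\begin{lemma}\label{match}
The constructions of Lemmas \ref{phase} and \ref{wave} apply to both $\cL_1$ and $\cL_2$, with the same $z_0$ and $y_0$, and with $C^\infty$ bounds independent of large $k$. The waves can be chosen so that, for each small $\eta$,
$$\psi_1-\psi_2\sim0,\qquad\p_s^m(U_1-U_2)\sim0\quad(m\ge0).$$
\end{lemma}

\begin{proof}
For initial data as in (H2), we have $\cL_1(u_1-u_2)=(\cL_2-\cL_1)u_2\approx0$ in $\cO$. Solving backward from $t=T$ and using (F1), we get
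\begin{equation}\label{inO}
u_1\approx u_2\quad\text{in }\cO.
\end{equation}
For fixed smooth data supported in $\{g>0\}$, the solutions for $\cL_1$ and $\cL_{2,\infty}$ are therefore equal in $\cO$.

Let $\tilde g$ be $g$ or $g_0$, and let $z\in\cO$ be near $z_0$. Suppose that $\Psi[\tilde g](z)>0$ for one of these two operators. By (F2), a maximizer $y\in\{g>0\}$ is joined to $z$ by a ray of that operator. By (F3) and (F1), $y$ also belongs to the set $D(z)$ of the other operator. As $\Psi_1[\tilde g]>0$ near $z_0$, we conclude that $\Psi_1[\tilde g]=\Psi_{2,\infty}[\tilde g]$ in $\cO$ near $z_0$. By continuity,
$$\Psi_{2,\infty}[g](z_0)=\Psi_{2,\infty}[g_0](z_0)=g(y_0).$$
Since $g_0<g$ away from $y_0$, the point $y_0$ belongs to $D_{2,\infty}(z_0)$ and maximizes $g$ there. So Lemma \ref{phase} applies to $\cL_{2,\infty}$, and hence to $\cL_2$ for large $k$.

In Lemma \ref{wave}, use the same initial values for the transport equations, and the same Borel cutoffs, for all the operators. By (H1), the resulting solutions $u_1,u_2$ have the same initial data. Mollifying these data at scale $\delta_k^q$ makes them moderate, and changes the solutions by $O(\delta_k^{q/4})$ in the energy norm. Since $q$ is arbitrary, (H2) and \eqref{inO} show that $u_1-u_2$ and $d(u_1-u_2)$ are negligible in $L^2_{\rm loc}(dx)$ on $\{t=T\}$ and on the time slices of $\cO$. This is uniform in $s$, because $s$ may depend on $k$.

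Near $(z_0,s_0)$ we have $du_i=H(\psi_i-s)\,dU_i$, and $|dU_i|$ is bounded below. Hence $|du_1-du_2|$ is bounded below when $s$ lies between $\psi_1$ and $\psi_2$. Integrating in $(x,s)$ shows that $\psi_1-\psi_2$ is negligible on the slices. It follows that $U_1-U_2$ and $d(U_1-U_2)$ are negligible there for $s\le\psi_1$, together with their $s$-derivatives. Finally, $\p_sU_i=-a_i$ and $dU_i=a_i\otimes d\psi_i$ at $s=\psi_i$. So $d(\psi_1-\psi_2)$ is negligible as well.
\end{proof}

\subsection{Estimates in a thin lens}
For small $r>0$, put
$$\cB_r=\{|x-x_0|^2-r\le\phi\le r,\ t\le T\},\qquad\cB_r^s=\cB_r\cap\{\psi_1\ge s\}.$$
The \emph{top} of these sets is the part where $\phi=r$ or $t=T$. We write $A\lesssim B$ if $A\le CB+(\text{negligible})$, where $C$ is independent of $k$, $r$ and $s$. The negligible term may depend on $r$. Unmarked norms are $L^2$ norms.

By \eqref{phi}, the lines in the direction $\p_t$ leave $\cB_r$ and $\cB_r^s$ through the top, after a length $O(r)$. The lines in the spatial direction $\nabla\phi(z_0)$ leave $\cB_r$ through $\{\phi=r\}$, also after a length $O(r)$. Therefore, on $\cB_r$,
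\begin{equation}\label{poinc}
\|f\|\lesssim r\|\p_tf\|\ \text{ if }f\sim0,\qquad\qquad\|f\|\lesssim r\|\nabla f\|\ \text{ if }f\approx0\text{ in }\cO.
\end{equation}
The first inequality also holds on $\cB_r^s$.

\begin{lemma}\label{energy}
Let $Y_0,\dots,Y_n$ be smooth $\R^N$-valued functions on $\cB_r^s$ that are negligible on its top. Then, on $\cB_r^s$,
\begin{equation}\label{en1}
\sum_{\alpha=0}^n\|Y_\alpha\|\lesssim r\Big\|\p_tY_0-\sum G_1^{jl}\p_jY_l\Big\|+r\sum_{j=1}^n\|\p_tY_j-\p_jY_0\|.
\end{equation}
In particular, if $w\sim0$, then
\begin{equation}\label{en2}
\|w\|_{H^1(\cB_r^s)}\lesssim r\|\cL_1w\|_{L^2(\cB_r^s)}.
\end{equation}
\end{lemma}

\begin{proof}
Put $e^0=\frac12(|Y_0|^2+\sum Y_j\cdot G_1^{jl}Y_l)$ and $e^j=-\sum_lY_0\cdot G_1^{jl}Y_l$. The Cauchy--Schwarz inequality for the form \eqref{pos} gives $|\sum\xi_je^j|\le v_1(z,\xi)e^0$. Also,
$$\p_te^0+\sum\p_je^j=Y_0\cdot\Big(\p_tY_0-\sum G_1^{jl}\p_jY_l\Big)+\sum(\p_tY_j-\p_jY_0)\cdot G_1^{jl}Y_l+O(e^0).$$
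Integrate over $\cB_r^s\cap\{\phi\ge b\}$. Apart from the top, the boundary has inward conormals $d\phi$, $d\psi_1$ and $d(\phi-|x-x_0|^2)$. All three satisfy $\tau\ge v_1(z,\xi)$, and the first does so strictly. Thus the three fluxes are nonnegative, and the flux through $\{\phi=b\}$ controls $e^0$. Integrating in $b\in[-r,r]$ and taking $r$ small gives \eqref{en1}. For \eqref{en2}, take $Y_0=\p_tw$ and $Y_j=\p_jw$, and use \eqref{poinc}.
\end{proof}

For a function $f(z,s)$, put $f^\circ(z)=f(z,\psi_1(z))$. At each $z\in\cB_r$, the variable $s\le\psi_1(z)$ runs over an interval whose length is bounded below independently of $r$. The one-dimensional Sobolev inequality on that interval, followed by Fubini's theorem, gives
\begin{equation}\label{trace}
\|f^\circ\|_{H^1(\cB_r)}\le C\sum_{m=0}^2\sup_s\|\p_s^mf(\cdot,s)\|_{H^1(\cB_r^s)}.
\end{equation}

\subsection{Stability up to a gauge transformation}\label{gauge}
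We begin with the algebraic step. Freeze $z$. For a covector $\ell=(\xi,v(\xi))$ on the fastest sheet, let $a(\ell)$ span $\ker\sigma(\ell)$.

\begin{lemma}\label{alg}
Let $\cL$ be admissible and non-degenerate, and let $\mathcal U$ be a nonempty open subset of the fastest sheet.
\begin{itemize}
\item[(i)] If $h(\zeta)$ is a polynomial matrix of degree at most one in $\tau$, and $h(\ell)a(\ell)=0$ on $\mathcal U$, then $h=0$.
\item[(ii)] If $M(\zeta)$ is a matrix of linear forms, and $a(\ell)$ is an eigenvector of $M(\ell)$ for all $\ell\in\mathcal U$, then $M(\zeta)$ is a linear form times $I$.
\end{itemize}
\end{lemma}

\begin{proof}
The homogeneous polynomial $\det\sigma$ is irreducible. Indeed, two nonconstant factors would have a common zero set of codimension at most two, contained in \eqref{nd}. The hypersurface $X=\{\det\sigma=0\}\subset\C^{n+1}$ is regular in codimension one. It is therefore normal \cite[Proposition II.8.23]{Ha}, which means that its coordinate ring is integrally closed in its function field. The real $n$-dimensional manifold $\mathcal U$ is Zariski dense in $X$. Wherever $\ker\sigma$ is a line, it is the range of the adjugate matrix $\operatorname{adj}\sigma$.

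(i) Write $h=h_0(\xi)+\tau h_1(\xi)$. The identity $h\operatorname{adj}\sigma=0$ extends from $\mathcal U$ to $X$. For generic $\xi$, the $2N$ roots $\pm\tau_1,\dots,\pm\tau_N$ of $\det\sigma$ are distinct. The kernels at $\tau_j$ and $-\tau_j$ are the same eigenline of $G(\xi)$. So $h_0(\xi)$ and $h_1(\xi)$ annihilate an eigenbasis, and $h=0$.

(ii) The eigenvalue $c$ satisfies $M\operatorname{adj}\sigma=c\operatorname{adj}\sigma$, so it extends to a rational function on $X$, homogeneous of degree one. It is a root of the monic polynomial $\det(cI-M(\zeta))$. By normality, $c$ is the restriction of a polynomial, and by homogeneity, of a linear form. Now apply (i) to $M-cI$.
\end{proof}

By Lemma \ref{phase}, the covectors $d\psi_1^\eta(z_0)$ fill an open subset of the fastest sheet. They span $\R^{n+1}$, because $v_1(z_0,\cdot)$ is a maximum of Euclidean norms, hence strictly convex and not linear on any open set. Choose $\eta_0,\dots,\eta_n$ for which they form a basis. By Lemma \ref{match}, the 1-jet of $\psi_2^\eta$ at $z_0$ tends to that of $\psi_1^\eta$. For large $k$, we can thus define a diffeomorphism $F$ on a fixed neighborhood of $z_0$ by
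\begin{equation}\label{F}
\psi_2^{\eta_j}\circ F=\psi_1^{\eta_j},\qquad j=0,\dots,n.
\end{equation}
Then $F-\mathrm{id}\sim0$.

Let $t_1=T$ if $t_0=T$. Otherwise, let $t_1<T$ be slightly larger than $t_0$. Let $\Phi_i$ be the matrix solution of $\cL_i\Phi_i=0$ with Cauchy data $(I,0)$ at $t=t_1$. It is invertible near $z_0$, and $\Phi_1-\Phi_2\sim0$ by (F1).

Put $P_1=\Phi_1^{-1}\cL_1\Phi_1$. Let $P_2$ be the pullback of $\Phi_2^{-1}\cL_2\Phi_2$ by $F$, multiplied on the left by the matrix that makes the coefficient of $\p_t^2$ equal to $I$. Both operators annihilate constant vectors. Hence, with $\p_0=\p_t$,
$$P_2-P_1=h(z,\p)+\sum_{\alpha=0}^n\beta^\alpha(z)\p_\alpha,$$
where $h(z,\zeta)$ is quadratic in $\zeta$ and has no $\tau^2$ term. Both $h$ and $\beta$ are $\approx0$ in $\cO$.

\begin{lemma}\label{key}
We have $P_1\approx P_2$ near $z_0$ in $\{t\le T\}$.
\end{lemma}

\begin{proof}
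In this proof we replace $U_1$, $U_2$ and $\psi_2$ by $\Phi_1^{-1}U_1$, $(\Phi_2^{-1}U_2)\circ F$ and $\psi_2\circ F$, keeping the same letters. Properties \eqref{exp} and \eqref{behind} now hold for $P_i$, Lemma \ref{match} remains valid, and \eqref{en2} holds with $P_1$. Put $c^\eta=\psi_1^\eta-\psi_2^\eta$. By \eqref{F}, we have $c^{\eta_0}=\dots=c^{\eta_n}=0$.

Lemma \ref{alg} is invariant under conjugation of the symbol. By finite dimensionality, there is a finite set $J\supset\{\eta_0,\dots,\eta_n\}$ for which both linear maps
\begin{align}
h&\longmapsto\big(h(d\psi_1^\eta)a_1^\eta\big)_{\eta\in J},\label{inj1}\\
\big(M,(c^\eta)_{\eta\in J}\big)&\longmapsto\Big(\big(c^\eta a_1^\eta-M(d\psi_1^\eta)a_1^\eta\big)_{\eta\in J},\ c^{\eta_0},\dots,c^{\eta_n}\Big)\label{inj2}
\end{align}
are injective at $z_0$. Here $h$ ranges over quadratic matrices without a $\tau^2$ term, $M(\zeta)=\sum M^\alpha\zeta_\alpha$ over matrices of linear forms, and the $c^\eta$ over real numbers. Indeed, for an element of the kernel of \eqref{inj2}, $M$ is scalar and vanishes on a basis. Both maps have smooth left inverses near $z_0$, independent of $k$.

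Now let $M^\alpha(z)$ be the matrix solution of
$$P_1M^\alpha=\chi\beta^\alpha,\qquad M^\alpha=\p_tM^\alpha=0\ \text{ at }t=t_1,$$
where $\chi$ is a fixed cutoff equal to $1$ near $z_0$. By (F1), $M\sim0$. Set
$$\cN=\|h\|_{L^2(\cB_r)}+\|M\|_{H^1(\cB_r)}+\sum_{\eta\in J}\|c^\eta\|_{H^1(\cB_r)}.$$
We shall prove that $\cN\lesssim r\cN$.

\emph{Step 1: the leading part of $U_1-U_2$.} Fix $\eta\in J$ and omit it from the notation. Put $w=U_1-U_2$. The function $P_2U_2$ vanishes for $s\le\psi_2$, so it is $O(|c|)$ for $s\le\psi_1$. Hence, on $\cB_r^s$,
$$P_1w=(P_2-P_1)U_2-P_2U_2=\sum\beta^\alpha\p_\alpha U_1+O(|h|+|dw|+|c|).$$
It follows that $W=w-\sum M^\alpha\p_\alpha U_1$ satisfies $W\sim0$ and
$$|P_1W|\le C\big(|dW|+|h|+|c|+|M|+|dM|\big).$$
The same computation applies to each $\p_s^mW$. We apply \eqref{en2}, absorb the first term on the right, and use \eqref{trace}. This gives
\begin{equation}\label{W}
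\|W^\circ\|_{H^1(\cB_r)}+\|(\p_sW)^\circ\|_{H^1(\cB_r)}\lesssim r\cN.
\end{equation}

\emph{Step 2: the estimate for $M$ and $c$.} By \eqref{exp}, we have $U_1^\circ=0$ and $(\p_\alpha U_1)^\circ=(\p_\alpha\psi_1)a_1$. Also $U_2^\circ=-c\,\tilde a$, where $\tilde a=a_2+O(c)$ is bounded in $C^\infty$. Therefore
$$c\,a_1-M(d\psi_1)a_1=W^\circ+c\,(a_1-\tilde a).$$
The function $a_1-\tilde a$ is negligible on the top of $\cB_r$, so $\sup_{\cB_r}|a_1-\tilde a|\lesssim r$. By \eqref{poinc},
$$\|c\,(a_1-\tilde a)\|_{H^1}\lesssim r\|dc\|+\|c\|\lesssim r\cN.$$
Using \eqref{W} and the left inverse of \eqref{inj2}, we obtain
\begin{equation}\label{Mc}
\|M\|_{H^1}+\sum_{\eta\in J}\|c^\eta\|_{H^1}\lesssim r\cN.
\end{equation}

\emph{Step 3: the estimate for $h$.} Subtracting the two polarization equations in \eqref{exp} gives
$$|h(d\psi_1)a_1|\le C\big(|dc|+|a_1-a_2|\big).$$
Moreover, $a_1-a_2=-(\p_sw)^\circ+O(c)=-(\p_sW)^\circ+O(|M|+|c|)$. By \eqref{W}, \eqref{Mc} and the injectivity of \eqref{inj1}, we get $\|h\|\lesssim r\cN$.

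Thus $\cN\lesssim r\cN$. For a fixed small $r$, it follows that $\cN$ is negligible. So $h\approx0$ and $M\approx0$ near $z_0$, and then $\beta^\alpha=P_1M^\alpha\approx0$ there.
\end{proof}

\subsection{Proof of Theorem \ref{whole}}
It remains to remove the gauge. Let $F^0$ be the time component of $F$, and let $F^1,\dots,F^n$ be its spatial components. By Lemma \ref{key}, the matrix $\sigma_1(z,\tau\,dF^0+\sum\xi_j\,dF^j)$ agrees with $\sigma_2(F(z),\xi,\tau)$, up to a negligible error and to left and right factors independent of $(\xi,\tau)$. The latter matrix has no $\tau\xi_j$ term. Hence
\begin{equation}\label{mixed}
(\p_tF^0)(\p_tF^j)\,I\approx G_1(\nabla F^0,\nabla F^j),\qquad j=1,\dots,n.
\end{equation}

Since $N\ge2$ and the largest eigenvalue is simple, $G_1(\xi)$ is never scalar for real $\xi\ne0$. So the linear map that sends $\xi$ to the trace-free part of $G_1(\xi,\cdot)$ is injective. As $dF$ is close to the identity, the trace-free part of \eqref{mixed} gives $\nabla F^0\approx0$. Then \eqref{mixed} gives $\p_tF^j\approx0$. Applying \eqref{poinc} to $F^0-t$ and $F^j-x_j$, we get $F\approx\mathrm{id}$ near $z_0$.

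We now have $\Phi_1^{-1}\cL_1\Phi_1\approx\Phi_2^{-1}\cL_2\Phi_2$. The coefficients of $\p_t$ give $\Phi_1^{-1}\p_t\Phi_1\approx\Phi_2^{-1}\p_t\Phi_2$, that is, $\p_t(\Phi_1\Phi_2^{-1})\approx0$. By \eqref{poinc}, $\Phi_1\approx\Phi_2$, and so $\cL_1\approx\cL_2$ near $z_0$. This contradicts $z_0\in S$. \qed

\subsection{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}
Let $z\in\cI$. Since $\Omega$ is convex, there is an affine function $g$ with $g\le0$ on $\Omega$ and $\Psi_1[g](z)>0$. In the setting of Theorem \ref{T3}, we take instead any nonconstant affine $g$ that is positive on $\overline\Omega$, so that $\Psi_1[g]>0$ on $\overline Q$. Lemma \ref{red} and Theorem \ref{whole} give $\cL_1\approx\cL_2$ near every point of $K$, respectively of $\overline Q$. By compactness, $d_k$ is negligible, as required. \qed

\section{Determination of the elastic parameters}\label{S4}

\subsection{Anisotropic media}
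Suppose that $\cL_1\approx\cL_2$ in a relatively open set that contains the causal future of each of its points. For a constant vector $e$, the functions $\rho_i^{1/2}e$ solve $\cL_iu=0$ and have the same Cauchy data at $t=T$. By (F1), $\rho_1\approx\rho_2$ in that set.

The linear map $\mathbf C\mapsto(\sum_{j,l}C_{ajbl}\xi_j\xi_l)_{a,b}$ is injective. Indeed, a tensor in its kernel is symmetric in $(a,j)$ and antisymmetric in $(j,l)$, and hence vanishes. So $\mathbf C_1\approx\mathbf C_2$ in the same set. Together with Theorem \ref{whole}, this proves Theorem \ref{T4}(a).

\subsection{Isotropic media}
The characteristic variety is now reducible, so Lemma \ref{alg} is not available. We keep the point $z_0$ and the waves of Subsection \ref{comp}, and show directly that $z_0\notin S$. Theorem \ref{T4}(b) then follows as above.

Write $[\rho]=\rho_1-\rho_2$, and similarly for other quantities. Let $f=([\rho],[\lambda],[\mu])$, where $\lambda_i,\mu_i$ are the Lam\'e parameters. By the preceding subsection, $f\approx0$ in $\cO$. Replace $U_i$ by $\rho_i^{-1/2}U_i$, which is a wave for $P_i=\rho_i^{-1}\mathcal E_i=\sigma_i(z,\p)+b_i(z,\p)$. Explicitly,
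\begin{align*}
\sigma(\zeta)&=\tau^2I-\rho^{-1}\big(\mu|\xi|^2I+(\lambda+\mu)\,\xi\otimes\xi\big),\\
\rho\,b(\zeta)a&=\tau(\p_t\rho)a-(\xi\cdot a)\nabla\lambda-(\xi\cdot\nabla\mu)a-(a\cdot\nabla\mu)\xi.
\end{align*}
In this subsection, $v_i=((\lambda_i+2\mu_i)/\rho_i)^{1/2}$ is the scalar pressure speed, so $\p_t\psi_i=v_i|\nabla\psi_i|$. We use $n+1$ values of $\eta$ for which the covectors $d\psi_1^\eta(z_0)$ form a basis. Put $c=[\psi]$ and
$$E=|f|+\sum_\eta\big(|c|+|dc|+|[a]|+|d[a]|+|[a']|\big).$$

\begin{lemma}\label{lame1}
Near $z_0$ we have $|\nabla f|\le CE$.
\end{lemma}

\begin{proof}
Let $\omega=\nabla\psi_1/|\nabla\psi_1|$, let $\Pi$ be the orthogonal projection onto $\omega^\perp$, and put $Z=\p_t-v_1\omega\cdot\nabla$. We have $\nabla\psi_i/|\nabla\psi_i|=\pm a_i/|a_i|$, with the same sign for $i=1,2$. Differentiating these identities and the eikonal equations, and subtracting, we get
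\begin{equation}\label{l1}
\Pi\nabla\p_\alpha c=O(E),\qquad Z\p_\alpha c=|\nabla\psi_1|\,\p_\alpha[v]+O(|f|+|dc|),\qquad0\le\alpha\le n.
\end{equation}
Consequently $\Pi\nabla[v]=O(E)$, and
\begin{equation}\label{l2}
(\sigma_1(\p)c)\,\omega=\big(\p_t^2c-v_1^2\nabla^2c(\omega,\omega)\big)\omega+O(E)
=|\nabla\psi_1|\big(\p_t[v]+v_1\omega\cdot\nabla[v]\big)\omega+O(E).
\end{equation}

The equation $P_iU_i=0$ at $s=\psi_i$ reads
$$\sigma_i(d\psi_i)a_i'+2\sigma_i(d\psi_i,\p)a_i+\big(\sigma_i(\p)\psi_i+b_i(d\psi_i)\big)a_i=0.$$
Subtracting gives $(\sigma_1(\p)c)\,\omega+[b](d\psi_1)\omega=O(E)$. With \eqref{l2}, this becomes
$$\Big(\rho_1\p_t[v]+v_1\p_t[\rho]+\omega\cdot\big(\rho_1v_1\nabla[v]-2\nabla[\mu]\big)\Big)\omega-\nabla[\lambda]=O(E).$$
Applying $\Pi$ gives $\Pi\nabla[\lambda]=O(E)$. The $n+1$ directions $\omega$ are not all parallel, so $\nabla[v]$ and $\nabla[\lambda]$ are $O(E)$. What remains is
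$$\rho_1\p_t[v]+v_1\p_t[\rho]-2\,\omega\cdot\nabla[\mu]=O(E).$$
The vectors $(\omega,1)$ form a basis, so $\nabla[\mu]=O(E)$. Finally, $\rho=(\lambda+2\mu)/v^2$ gives $\nabla[\rho]=O(E)$.
\end{proof}

\begin{lemma}\label{lame2}
On $\cB_r$ we have $\|E\|\lesssim r\|\nabla f\|$.
\end{lemma}

\begin{proof}
By \eqref{poinc}, $\|f\|\lesssim r\|\nabla f\|$. The integral curves of $Z$ are causal, so they leave $\cB_r$ through its top after a length $O(r)$. Integrating the second identity in \eqref{l1}, with $\alpha\ge1$, along them gives
$$\|\nabla c\|\lesssim r\big(\|\nabla f\|+\|f\|+\|dc\|\big).$$
The eikonal equations give $|\p_tc|\le C(|\nabla c|+|f|)$. Hence $\|c\|_{H^1}\lesssim r\|\nabla f\|$.

Let $w=U_1-U_2$. On $\cB_r^s$,
$$P_1w=-\p_t\log(\rho_1/\rho_2)\,\p_tU_2+O(|f|+|\nabla f|+|c|).$$
To remove the time derivative of the density, put $Y_0=\p_tw+\log(\rho_1/\rho_2)\p_tU_2$ and $Y_j=\p_jw$. These functions are negligible on the top. Both expressions on the right of \eqref{en1} are $O(|Y|+|f|+|\nabla f|+|c|)$. Thus
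$$\|w\|_{H^1(\cB_r^s)}\lesssim r\|\nabla f\|_{L^2(\cB_r)},$$
and the same holds for each $\p_s^mw$. The functions $[a]+(\p_sw)^\circ$ and $[a']-(\p_s^2w)^\circ$ are smooth multiples of $c$. So \eqref{trace} completes the proof.
\end{proof}

The two lemmas give $\|\nabla f\|\lesssim r\|\nabla f\|$. For small $r$ we conclude that $f\approx0$ near $z_0$. This contradicts $z_0\in S$ and completes the proof of Theorem \ref{T4}. \qed

\section{Discussion of the non-degeneracy condition}\label{S5}

\begin{lemma}
The set \eqref{nd} has codimension at least three for all symbols $G$ outside a proper algebraic set. The same holds within the class of stiffness tensors. For $n=3$, every cubic crystal with $c_{11}>c_{44}$, $c_{12}+c_{44}>0$ and $c_{11}-c_{12}\ne2c_{44}$ is non-degenerate, and its fastest speed is simple.
\end{lemma}

\begin{proof}
For each complex $\xi\ne0$, the map $G\mapsto G(\xi)$ is onto the complex symmetric matrices. This remains true for stiffness tensors, because $a\mapsto a\otimes\xi+\xi\otimes a$ is injective. By algebraic parametric transversality, for generic $G$ the map $\zeta\mapsto\sigma(\zeta)$, $\xi\ne0$, is transversal to the manifolds of symmetric matrices of each fixed rank. The differential of the determinant vanishes only in corank at least two, and these matrices have codimension three. This proves the first two claims.

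For a cubic crystal of unit density,
$$G(\xi)=c_{44}(\xi\cdot\xi)I+b\,\xi\otimes\xi+\kappa\operatorname{diag}(\xi_j^2),\qquad b=c_{12}+c_{44},\quad\kappa=c_{11}-c_{12}-2c_{44}.$$
Here $b>0$, $b+\kappa>0$ and $\kappa\ne0$. The $2\times2$ minors show that $\sigma(\zeta)$ can have rank at most one only when $\xi$ is a multiple of a coordinate vector or of $(1,\pm1,\pm1)$. At these vectors, the double eigenvalue is positive and smaller than the third one. So the fastest speed is simple, and $G(\xi)$ has rank at least two for all complex $\xi\ne0$.

At any other point of \eqref{nd}, the kernel of $\sigma$ is spanned by one vector $a$, and $a\cdot(\p_\zeta\sigma)a=0$. This says that $\tau\,a\cdot a=0$ and $G(a)\xi=0$.

If $\tau=0$, then $\xi$ is a singular point of the projective curve $\det G=0$. On the line $\xi_3=0$,
$$\det G=c_{44}(\xi\cdot\xi)\big(c_{44}c_{11}(\xi\cdot\xi)^2+\kappa(2b+\kappa)\xi_1^2\xi_2^2\big).$$
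The quartic factor vanishes at neither $(1,1)$ nor $(1,\sqrt{-1})$, so all six zeros are simple. Hence the curve is reduced and has finitely many singular points.

If $a\cdot a=0$, then $0=\det G(a)=\kappa^2(3b+\kappa)a_1^2a_2^2a_3^2$. This leaves finitely many directions $a$, and each of them determines the direction of $\xi$. In all, \eqref{nd} is a finite union of lines in $\C^4$.
\end{proof}

Thus Theorem \ref{T4}(a) applies, for example, to such a crystal whose density, moduli and orientation undergo arbitrarily large smooth changes in space and time. The competing medium need not be cubic.

Finally, uniqueness can fail without non-degeneracy. Let $\Box=\p_t^2-\Delta$ and $\cL_1=\operatorname{diag}(\p_t^2-4\Delta,\Box)$. Take a small nonzero $\chi\in C_0^\infty(Q)$ that is odd under $t\mapsto T-t$. Put $F^0=t+\chi$. Let $F^j$ equal $x_j$ at $t=0$ and be constant along the Minkowski gradient of $F^0$. By symmetry, $F$ is the identity near $\p Q$.

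In the coordinates $F$, the operator $\Box$ has no mixed derivatives $\p_t\p_j$. Divide it by the coefficient of $\p_t^2$. The coefficient of $\p_t$ is then odd, so it can be removed by conjugating with a function equal to $1$ near $\p Q$. We obtain a scalar operator $\cL'$ of the form \eqref{L}. It differs from $\Box$, since otherwise $F$ would be conformal, and hence the identity by Liouville's theorem. The operator $\cL_2=\operatorname{diag}(\p_t^2-4\Delta,\cL')$ is admissible and satisfies $\Gamma_2=\Gamma_1$, although $\cL_2\neq\cL_1$.

\end{document}
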